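\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{List}[thm]{List}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\pp}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\mult}{mult}

\title{The number of moduli of log-canonical pairs and stable surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a two-dimensional log-canonical pair with reduced boundary
and $K_X+\Delta$ ample has fewer than $10(K_X+\Delta)^2+38$ moduli,
whatever its Cartier index. Both constants are optimal. We determine the
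dimension of the moduli space of Gorenstein stable surfaces for every
value of $K^2$. In arbitrary dimension, we show that the number of moduli
of a stable pair is at most linear in its volume.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Curves of genus $g\ge2$ have $3g-3$ moduli, and allowing stable curves
does not change this number. For minimal surfaces of general type there
is no such formula, but there are upper bounds: Catanese \cite{Cat}
obtained $10\chi+3K^2+108$, and Guerra and Pirola \cite{GP} improved this
to $11\chi+K^2$.

These bounds do not control the moduli space of stable surfaces
\cite{KSB,Kol23}, which has whole components without smooth members.
Rana and Rollenske \cite{RR} found such components of dimension
$\frac92K^2+11$, and others arise from elliptic surfaces with the section
contracted \cite{BFH}. Stable varieties of given dimension and volume are
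bounded \cite{Ale,HMX18}, but we know of no earlier estimate for the
dimension of their moduli space in terms of the volume, even for
surfaces. One difficulty is that an upper bound on the volume bounds
neither the Cartier index nor the Picard number of a resolution.

Franciosi, Pardini and Rollenske \cite{FPR} approach Gorenstein stable
surfaces with $K^2=1$ by classifying the pairs that occur as their
normalisations. We also begin with pairs, but allow any volume and any
index.

\begin{thm}\label{thm:pairs}
Consider a family of two-dimensional log-canonical pairs $(X,\Delta)$
with $\Delta$ reduced, possibly zero, $K_X+\Delta$ ample and
$(K_X+\Delta)^2=v$.

Then its number of moduli satisfies $M<10v+38$. If
$M>\frac{37}{4}v+33$, then the very general $X$ is birational to a
properly elliptic surface.
\end{thm}

Both constants in the first inequality are optimal: the surfaces $(R_n)$
of List~\ref{list} have unbounded volume and $10v+38-40/n$ moduli.

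In the Gorenstein case we obtain the exact answer for every volume,
including for non-normal and reducible surfaces.

\begin{thm}\label{thm:gor}
The moduli space of Gorenstein stable surfaces with $K^2=v$ has dimension
$\mu(v)$, where
\[
\mu(1)=28,\quad \mu(2)=36,\quad \mu(3)=34,\quad \mu(4)=42,\qquad
\mu(v)=10v\ \text{ for } v\ge5 .
\]
For $v\ge5$ exactly one irreducible component has dimension $10v$. Its
general member is not smoothable, and is obtained by contracting the
section of an elliptic surface over an elliptic curve.
\end{thm}

Linear growth holds in every dimension.

\begin{thm}\label{thm:linear}
Let $n\ge1$ and let $I\subset(0,1]\cap\QQ$ satisfy the descending chain
condition. There is a constant $c=c(n,I)$ such that every family of
$n$-dimensional stable pairs with coefficients in $I$ and volume $v$ has
at most $cv$ moduli.

In particular, the moduli space of stable $n$-folds of volume $v$ has
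dimension at most $c(n)v$.
\end{thm}

Products of a curve with a fixed variety show that the order of growth is
optimal. We do not determine the best constant for reducible surfaces of
arbitrary index. Section~\ref{sec:stable} shows that asymptotically it
lies between $35/3$ and $17566$.

Theorem~\ref{thm:pairs} is proved in Section~\ref{sec:pairs}. The main
step avoids the Cartier index by passing to the minimal resolution $Y$,
with its reduced boundary $D$, and estimating both the Euler
characteristic and the obstruction space of $T_Y(-\log D)$ through the
Zariski decomposition of $K_Y+\frac12D$. Halving the boundary is an idea
we take from Palka's work on cuspidal curves \cite{Pal}.
Section~\ref{sec:gor} sharpens the estimates for Gorenstein pairs, and
Section~\ref{sec:stable} deduces Theorem~\ref{thm:gor} by gluing.
Theorem~\ref{thm:linear} is proved in Section~\ref{sec:higher}.

\subsection*{Notation and conventions}
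The ground field is $\mathbb C$. We write lc for log-canonical and
$\chi(Y)$ for $\chi(\OO_Y)$. A stable pair is a connected projective
semi-log-canonical pair with $K_X+\Delta$ ample; its automorphism group
is finite \cite{Kol23}.

Families have an irreducible base $T$. The \emph{number of moduli} of a
family is $\dim T$ minus the dimension of the locus of members isomorphic
to a very general member $Z$. We denote it by $M(Z)$. It is unchanged by
dominant base change, so constructions on $Z$, such as resolutions and
minimal models, may be assumed to take place in the family. If $Z$ is
determined by $Z'$ up to countably many choices, then $M(Z)\le M(Z')$.
For a normal crossing pair, the Kodaira--Spencer map gives
$M(Y,D)\le h^1(T_Y(-\log D))$.

\section{Moduli of pairs}\label{sec:pairs}

In this section we prove Theorem~\ref{thm:pairs}. We first describe the
pairs that turn out to be extremal.

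\begin{List}\label{list}
Let $S\to C$ be a Weierstrass fibration with at most Du Val
singularities, with fibre $F$ and section $\Sigma$, where
$\Sigma^2=-n<0$. Let $X$ be obtained by contracting $\Sigma$.
\begin{itemize}
\item[$(R_n)$] $C=\pp^1$, $n\ge3$ and $\Delta=0$.
\item[$(F_n)$] $C=\pp^1$ and $\Delta$ is the image of two smooth fibres.
\item[$(E_n)$] $C$ is an elliptic curve and $\Delta=0$.
\end{itemize}
The pull-back of $K_X+\Delta$ is numerically
$\frac{n-2}{n}(\Sigma+nF)$ in the first case and $\Sigma+nF$ in the other
two. The pairs $(F_1)$ belong to the type $(dP)$ of \cite{FPR}.
\end{List}

Each type has an irreducible parameter space. The Weierstrass
coefficients $g_2,g_3$ depend on $10n+2$ parameters over $\pp^1$ and on
$10n$ over an elliptic curve. Accounting for their scaling and for the
moduli and automorphisms of $C$ gives Table~\ref{tab}.

\begin{table}[ht]
\caption{Invariants of the extremal pairs}\label{tab}
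\begin{tabular}{cccc}
\toprule
Case & volume & moduli & $K_X+\Delta$ Cartier\\
\midrule
$(R_n)$ & $(n-2)^2/n$ & $10n-2$ & no\\
$(F_n)$ & $n$ & $10n$ & yes\\
$(E_n)$ & $n$ & $10n$ & yes\\
\bottomrule
\end{tabular}
\end{table}

We will use the following form of the classical characteristic map.

\begin{lem}\label{lem:char}
Let $P$ be a smooth variety of dimension $r+1$. Let
$f_t\colon V_t\to P$ be a family of morphisms from smooth projective
$r$-folds, generically finite onto their images. Then the images form a
family of dimension at most $h^0(K_{V_t}-f_t^*K_P)$, for general $t$.
\end{lem}
\begin{proof}
Cutting down $T$, we may assume that each image occurs finitely often.
Lift a vector $\xi\in T_tT$ locally to the total space, and take the
determinant of $df$ on this lift and on $T_{V_t}$. The result is a
section of $K_{V_t}-f_t^*K_P$, independent of the lift and linear in
$\xi$. If this linear map had a kernel for general $t$, there would be an
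analytic arc in $T$ over which $f$ has rank $r$. The image would be
constant along this arc, a contradiction.
\end{proof}

From now on $(X,\Delta)$ is the very general member of a family as in
Theorem~\ref{thm:pairs}, and $M=M(X,\Delta)$. Let
$\epsilon\colon Y\to X$ be the minimal resolution, put $K=K_Y$, and write
\[
L=\epsilon^*(K_X+\Delta)=K+B,\qquad B=\sum b_iD_i\quad(0<b_i\le1),
\qquad D=\sum D_i .
\]
The curve $D$ is nodal, by the classification of lc singularities
\cite[\S4.1]{KM}. We also write $\Delta$ for its strict transform. The
divisor $L$ is positive on every $(-1)$-curve, and it is the positive part
of the Zariski decomposition of $K+D$.

Let $g_i$ be the geometric genus of $D_i$, let $e_i=-D_i^2$, and set
$\gamma=\sum\max(g_i-1,0)$. The inequality
$LD_i\ge2p_a(D_i)-2+(1-b_i)e_i$ gives
\begin{equation}\label{eq:gamma}
2\gamma\le L\Delta .
\end{equation}
It also shows that
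\begin{equation}\label{eq:coeff}
\text{if $b_i<1$, then $D_i\cong\pp^1$, $LD_i=0$ and $b_i\ge1-2/e_i$.}
\end{equation}

For any reduced curve on a smooth surface we define
\[
\varphi(Y,D)=-K(2K+D)+\sum(g_i-1).
\]
In our case $T_Y/T_Y(-\log D)$ is the direct sum of the normal bundles
$N_i$ of the immersed normalisations of the $D_i$, and
$\deg N_i=2g_i-2-KD_i$. Moreover $h^0(T_Y(-\log D))=0$ and
$\chi(T_Y)=2K^2-10\chi(Y)$. Serre duality therefore gives
\begin{equation}\label{eq:basic}
M\le10\chi(Y)+\varphi(Y,D)+w,\qquad
w:=h^0\bigl(\Omega^1_Y(\log D)\otimes K\bigr).
\end{equation}

\begin{lem}\label{lem:blow}
Let $\sigma\colon Y\to Y_0$ be a birational morphism to a smooth surface
and let $D_0=\sigma_*D$. Then each blow-up composing $\sigma$ is centred
at a singular point of the image of $D$. Consequently
$M\le M(Y_0,D_0)$ and $\varphi(Y,D)\le\varphi(Y_0,D_0)$.
\end{lem}
\begin{proof}
Let $p\in Y'$ be one of the centres, and let $B',D'$ be the images of
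$B,D$ on $Y'$. The total transform $E\subset Y$ of the exceptional curve
contains a $(-1)$-curve, so $0<LE\le\mult_pB'-1$. Hence
$\mult_pD'\ge2$. Thus $(Y_0,D_0)$ determines $(Y,D)$, and its lc model
$(X,\Delta)$, up to countably many choices. The blow-up changes $\varphi$
by $2-\mult_pD'\le0$, whether or not the exceptional curve belongs to the
boundary.
\end{proof}

We will repeatedly use a consequence of the minimality of the negative
part in a Zariski decomposition: if $Q$ has positive part $P$, if $A$ is
nef and if $Q-A$ is pseudoeffective, then $P-A$ is pseudoeffective. The
next lemma extends the logarithmic Noether inequality of Tsunoda and
Zhang \cite{TZ}. We write $A_m$ for the moving part of $|A|$.

\begin{lem}\label{lem:noether}
In the above set-up:
\begin{enumerate}
\item Let $F\not\equiv0$ be a nef integral divisor. If $a>0$ is rational
and $K+D-aF$ is pseudoeffective, then $v\ge aLF>a-2$.
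\item Let $N$ be a nef $\QQ$-divisor, $A$ an effective divisor and $t$ a
positive integer. If $L-N$ and $tN-A_m$ are pseudoeffective, then
\[
A_m^2\le t^2N^2,\qquad h^0(A)\le\max\{A_m^2+2,\ tNL+2t+1\}.
\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) The divisor $L-aF$ is pseudoeffective, so $v\ge aLF$. Let $x_i$ be
the coefficient of $D_i$ in its negative part and put $d_i=FD_i$. If
$b_i<1$, intersecting the positive part with $D_i$ gives
$x_ie_i\ge ad_i$. Hence $x_i\ge\frac a2(1-b_i)d_i$ by \eqref{eq:coeff}.
Since $d_i^2\ge d_i$, we get
\[
LF\ge\sum x_id_i\ge\frac a2(D-B)F=\frac a2\bigl((K+D)F-LF\bigr).
\]
Now $(K+D)F\ge LF>0$, and $(K+D)F$ is an integer. Thus $LF\ge a/(a+2)$,
and $aLF>a-2$.

(ii) The first inequality holds because $A_m$ and $N$ are nef. If the
image of $|A|$ is a surface, its degree lies between $h^0(A)-2$ and
$A_m^2$. If it is a curve, then $A_m\equiv aF$ with $F$ a nef curve and
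$a\ge h^0(A)-1$. By (i), $NL\ge\frac atLF>\frac at-2$.
\end{proof}

Since $K+D$ is pseudoeffective, every torsion-free quotient of
$\Omega^1_Y(\log D)$ has pseudoeffective determinant. This is a theorem
of Campana and P\u{a}un \cite{CP}; one reduces to simple normal crossings
by blowing up the nodes of $D$. It follows that
\begin{equation}\label{eq:CP}
\text{$2K+D-A$ is pseudoeffective for every line bundle
$A\subset\Omega^1_Y(\log D)\otimes K$.}
\end{equation}

We now come to the main estimate.

\begin{lem}\label{lem:psef}
If $K+\frac12D$ is pseudoeffective, then
$M\le\frac{37}{4}v+10\chi(Y)+12$.
\end{lem}
\begin{proof}
Let $K+\frac12D=N+R$ be the Zariski decomposition, with $N$ nef. The
divisor $G=L-N=B-\frac12D+R$ is effective by the negativity lemma, since
$-G$ is $\epsilon$-nef and $\epsilon_*G\ge0$. Put
\[
x=N^2,\qquad y=NG,\qquad z=LG .
\]
These numbers are non-negative, $NL=x+y$ and $v=x+y+z$.

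\smallskip\noindent
\textbf{Step 1:} \emph{$\varphi(Y,D)\le-2x+\frac94y+z$.}

Contract successively the $(-1)$-curves in the support of the image of
$R$. We obtain a smooth surface $Y_0$ with $K_0+\frac12D_0=N_0+R_0$,
where $N$ is the pull-back of $N_0$. The components of $R_0$ are negative
curves other than $(-1)$-curves, so $K_0R_0\ge0$. Hence
$-K_0(2K_0+D_0)\le-2K_0N_0=ND-2x$. By Lemma~\ref{lem:blow},
\begin{equation}\label{eq:phi}
\varphi(Y,D)\le-2x+{\sum}'(ND_i+g_i-1),
\end{equation}
the sum being over the components not contracted in $Y_0$.

Let $\beta_i$ be the coefficient of $D_i$ in $G$. We claim that
\begin{equation}\label{eq:local}
ND_i+g_i-1\le\tfrac94\beta_i\,ND_i+\max(g_i-1,0).
\end{equation}
This is clear if $ND_i=0$. It is also clear if $b_i=1$, since then
$\beta_i\ge\frac12$. In the remaining case $g_i=0$ and $D_i$ is not a
component of $R$, so $\beta_i=b_i-\frac12$. By \eqref{eq:coeff},
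\[
0<ND_i=-GD_i\le\beta_ie_i\le\frac{4\beta_i}{1-2\beta_i}.
\]
Therefore
\[
1-\frac1{ND_i}\le\frac32-\frac1{4\beta_i}\le\frac94\beta_i ,
\]
which proves \eqref{eq:local}. Finally $\sum\beta_iND_i\le y$, and
$\gamma\le\frac12L\Delta\le z$ because $G\ge\frac12\Delta$. Step 1
follows from \eqref{eq:phi}.

\smallskip\noindent
\textbf{Step 2:} \emph{$w\le\frac{45}{4}x+5y+12$.}

Let $A$ be the saturated line subsheaf of $\Omega^1_Y(\log D)\otimes K$
containing a non-zero section. By \eqref{eq:CP}, the divisor $2N-A_m$ is
pseudoeffective. Lemma~\ref{lem:noether} gives
\[
A_m^2\le4x,\qquad h^0(A)\le\max\{A_m^2+2,\ 2x+2y+5\}.
\]
This suffices if all sections lie in $A$.

Otherwise choose two generically independent sections, with saturations
$A,A'$ such that $A_m^2\le(A'_m)^2$. Their wedge product shows that
$3K+D-A-A'$ is effective. Since $3K+D\le3(K+\frac12D)$, the divisor
$3N-A_m-A'_m$ is pseudoeffective. The Index Theorem now gives
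\[
4A_m^2\le(A_m+A'_m)^2\le9x ,
\]
so $h^0(A)\le\frac94x+2y+5$. Lemma~\ref{lem:noether} with $t=3$ gives
$h^0(3K+D)\le9x+3y+7$. Since $w\le h^0(A)+h^0(3K+D-A)$, Step 2 follows.

\smallskip
By \eqref{eq:basic} we conclude that
$M\le10\chi(Y)+12+\frac{37}{4}x+\frac{29}{4}y+z$.
\end{proof}

\begin{lem}\label{lem:notpsef}
If $K+\frac12D$ is not pseudoeffective, then $M<6v+21$.
\end{lem}
\begin{proof}
Here $w=0$ by \eqref{eq:CP}. The minimal model program for the klt pair
$(Y,\frac12D)$ ends with a Mori fibre space $(Z,\frac12D_Z)$.

Suppose that $Z$ has Picard number one. Then $-(K_Z+\frac12D_Z)$ and
$-K_Z$ are ample, and $Y$ is rational. The morphism $Y\to Z$ factors
through the minimal resolution $Y_0$ of $Z$. On $Y_0$, the divisor
$K_0+\frac12D_0$ is the pull-back of $K_Z+\frac12D_Z$ plus an effective
exceptional divisor. Hence $K_0(2K_0+D_0)>0$ and
$\varphi(Y,D)\le\gamma$. Lemma~\ref{lem:noether} with $N=L$ gives
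$\gamma\le h^0(\omega_D)\le h^0(K+D)\le v+3$, so $M\le v+13$.

Otherwise $Y$ has a $\pp^1$-fibration whose fibre $F$ satisfies $DF<4$.
As $LF>0$, the horizontal part $H$ of $D$ has $HF=3$. The multiplicities
of the $(-1)$-curves in a reducible fibre add up to at least $2$, so one
of these curves has intersection at most $1$ with $H$. Contracting such
curves repeatedly gives a morphism $\sigma\colon Y\to Y_0$ to a
$\pp^1$-bundle. Write
\[
D_0=H_0+F_1+\dots+F_s,\qquad K_0+\tfrac23H_0\equiv aF,\qquad
\chi=\chi(Y).
\]
From $K_0^2=8\chi$ we get $K_0H_0=-3a-12\chi$ and
$p_a(H_0)-1=3a+3\chi$. The sum of the $g_i-1$ over the components of
$H_0$ is at most $p_a(H_0)-1$. Thus $\varphi(Y_0,D_0)\le6a-\chi+s$, and
\begin{equation}\label{eq:tri}
M\le9\chi+6a+s .
\end{equation}
By construction $K+H\ge\sigma^*(K_0+H_0)$. Likewise
$K+\sum\tilde F_j\ge\sigma^*(K_0+\sum F_j)$, where $\tilde F_j$ is the
strict transform. Combining these with weights $\frac23$ and $\frac13$
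shows that $K+D-(a+\frac s3)F$ is pseudoeffective. So $a+\frac s3<v+2$
by Lemma~\ref{lem:noether}, and \eqref{eq:tri} gives the claim.
\end{proof}

If $\kappa(Y)\ge0$, let $\sigma\colon Y\to S$ be the morphism to the
minimal model. Since $L-\sigma^*K_S-\Delta$ is effective,
\begin{equation}\label{eq:min}
v\ge L\,\sigma^*K_S+L\Delta,\quad\text{with equality only if $Y=S$.}
\end{equation}
By Lemma~\ref{lem:blow}, $M\le M(S,\sigma_*D)$. Once $S$ is fixed,
Lemma~\ref{lem:char} shows that a curve $\sigma(D_i)$ depends on at most
$g_i$ parameters, and on at most $\max(g_i-1,0)$ if $K_S\sigma(D_i)>0$.

\begin{lem}\label{lem:k2}
If $\kappa(Y)=2$, then $M\le M(S)+\gamma\le\frac{13}{2}v+33$.
\end{lem}
\begin{proof}
Curves orthogonal to $K_S$ are rigid, which gives the first inequality.
By \cite[Thm.~2.5.1]{GP} and Noether's inequality,
$M(S)\le11\chi(S)+K_S^2\le\frac{13}{2}K_S^2+33$. Moreover
$v\ge K_S^2+2\gamma$ by \eqref{eq:gamma} and \eqref{eq:min}.
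\end{proof}

It remains to treat $\kappa(Y)=1$. Let $S\to C$ be the elliptic
fibration, with fibre $F$ and $k$ multiple fibres, and put $g=g(C)$ and
$n=\chi(S)$. Then $K_S\equiv\delta F$, where $\delta>0$ and
$\delta\ge2g-2+n+k/2$. Let $s$ be the number of components of
$\sigma_*D$ that are smooth fibres of multiplicity one.

\begin{lem}\label{lem:k1}
If $\kappa(Y)=1$, then:
\begin{enumerate}
\item $M\le M(S)+s+\gamma$ and $v\ge(\delta+s)LF+2\gamma$.
\item If $g=0$, then $M(S)\le10n+k-2\le10\delta+18$, and $M<10v+38$.
\item If $g\ge1$, then $M+\gamma\le10v$, with equality only for type
$(E_v)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Horizontal curves have positive canonical degree, and components of
singular or multiple fibres are rigid. This gives the first inequality.
The strict transforms of the $s$ smooth fibres $F_j$ have coefficient $1$
in $B$. Hence $L\ge\sigma^*(K_S+\sum F_j)+\Delta_h$, where $\Delta_h$ is
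the horizontal part of $\Delta$. Intersect with $L$ and use
$L\Delta_h\ge2\gamma$.

Before proving (ii) and (iii), we count the moduli of $S$. Given the
Jacobian fibration $J$ and the position of the multiple fibres, there are
countably many choices for $S$. Indeed, over the open set $U\subset C$ of
smooth fibres, $S$ defines a torsion class in $H^1(U,J)$, and the groups
$H^1(U,J[m])$ are finite. Up to finitely many choices, $J$ is determined
by $C$, by the divisors of its non-zero Weierstrass coefficients, of
total degree at most $10n$, and by one scalar. Thus
\[
M(S)\le10n+k+3g-2 .
\]
If $g=1$ and $n>0$, the count for $(E_n)$ improves this to
$M(S)\le10n+k$.

(ii) Since $BF=LF>0$, there is a horizontal component $D_1$. The number
$u=\delta\,D_1F=K_S\sigma(D_1)$ is a positive integer, and $KD_1\ge u$.
By \eqref{eq:coeff} we have $b_1\ge u/(u+2)\ge\frac13$. Thus (i) yields
\[
v\ge\frac{u^2}{u+2}+\frac s3+2\gamma,\qquad M\le10u+18+s+\gamma .
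\]
It follows that $M\le10v+38-40/(u+2)$.

(iii) Horizontal curves are irrational, so $LF\ge1$ by \eqref{eq:coeff}.
The count above gives $M(S)\le10\delta$, with equality only if $g=1$ and
$k=0$. So $M+\gamma\le10v$ by (i). Equality also forces $LF=1$ and
$v=\delta=n$. Then $Y=S$ and $\Delta=0$ by \eqref{eq:min}, and $D$
contains a section contracted by $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
If $\kappa(Y)\le0$, then $\chi(Y)\le2$, so $M\le\frac{37}{4}v+32$ by
Lemmas~\ref{lem:psef} and~\ref{lem:notpsef}. The cases $\kappa(Y)=2$ and
$\kappa(Y)=1$ are Lemmas~\ref{lem:k2} and~\ref{lem:k1}.
\end{proof}

\section{Gorenstein pairs}\label{sec:gor}

We keep the notation of Section~\ref{sec:pairs} and assume that
$K_X+\Delta$ is Cartier. Then $B=D$, the number $L\Delta=(K+D)D$ is even,
and $v=KL+L\Delta$. Let $\lambda$ be the number of connected components
of $\Delta\subset X$ that are smooth curves of genus $2$. Note that
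$\lambda\le\gamma\le\frac12L\Delta$.

\begin{prop}\label{prop:gor}
If $\Delta=0$, then $M\le\mu(v)$, and for $v\ge5$ equality holds only for
type $(E_v)$. If $\Delta\ne0$, then one of the following holds:
\begin{itemize}
\item[(a)] $M+\lambda<10v$;
\item[(b)] $v\le2$, $\Delta$ is irreducible, $L\Delta=2$ and
$M\le10v+\lambda$;
\item[(c)] $(X,\Delta)$ is of type $(F_v)$.
\end{itemize}
\end{prop}

We need a statement on smooth surfaces first.

\begin{lem}\label{lem:smooth}
Let $S$ be a minimal surface of general type. Then $M(S)\le\mu(K_S^2)$,
with strict inequality if $K_S^2\ge5$. If $K_S^2=2$ and $|K_S|$ is not
base point free, then $M(S)\le32$.
\end{lem}
\begin{proof}
Write $K=K_S$. Irregular surfaces satisfy $K^2\ge2\chi$
\cite[Lemma~14]{Bom}. Hence the bound $M(S)\le11\chi+K^2$ and Noether's
inequality leave only regular surfaces with $(K^2,p_g)$ in the following
three groups:
\begin{gather*}
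(1,2),\ (2,3),\ (3,3),\ (4,4);\qquad
(5,4),\ (6,4),\ (6,5),\ (7,5),\ (8,6);\\
(2,2),\ (3,2),\ (4,3).
\end{gather*}
The first two groups were classified by Horikawa \cite{Hor}. Their moduli
spaces have dimension $28,36,34,42$ in the first group and less than
$10K^2$ in the second, and $|K|$ is free in the case $(2,3)$. For the
third group we use $M(S)\le10\chi-2K^2+h^0(\Omega^1_S(K))$. It suffices
to bound the last term by $6,10,10$ respectively.

If $Z$ is an effective divisor with $KZ=0$, then $H^0(\Omega_S^1(Z))=0$,
because $q=0$ and $1$-forms extend over resolutions of quotient
singularities. By the Index Theorem and parity, a moving curve $F$ has
$KF\ge2$, and $F^2=0$ if $KF=2$ and $K^2\ge3$. If $p_g=3$ and the
canonical image is a surface, the moving part $C$ of $|K|$ has $C^2\ge2$,
which likewise forces $KC=4$. So there are two cases.

\smallskip\noindent
\textbf{Case 1:} \emph{$K\sim C+Z$, where $C$ is a general irreducible
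moving curve and $KZ=0$.}

Let $\nu\colon\tilde C\to S$ be the normalisation of $C$, of genus $g$.
The differential of $\nu$ exhibits $\nu^*\Omega^1_S(K)$ as an extension
of a line bundle $A_2\subset K_{\tilde C}+\nu^*K$ by a line bundle $A_1$.
Their degrees satisfy $a_1+a_2=3K^2$. Since $C$ moves, its normal sheaf
modulo torsion has a section, so $a_1\le K^2$. Thus
\[
0\le a_1\le a_2-K^2\le2g-2\le2K^2\le a_2 .
\]
Clifford's theorem and Riemann--Roch give
\[
h^0(\Omega^1_S(K))\le h^0(A_1)+h^0(A_2)
\le\tfrac12a_1+1+a_2+2-g\le2K^2+2 .
\]

\smallskip\noindent
\textbf{Case 2:} \emph{$K\sim F+\Theta+Z$, where $|F|$ is a free pencil of
genus $2$, $KZ=0$, and either $K^2=4$ and $\Theta=F$, or $K^2=3$ and
$\Theta$ is irreducible with $K\Theta=1$.}

For an integral curve $\Gamma$ and a divisor $P$, the conormal sequence
gives
\[
h^0(\Omega_S^1(P))-h^0(\Omega_S^1(P-\Gamma))
\le h^0(\OO_\Gamma(P-\Gamma))+h^0(\Omega^1_\Gamma(P)).
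\]
Apply this to $(P,\Gamma)=(K,F)$ and $(K-F,\Theta)$. For $\Gamma=F$ the
right-hand side is $2+3$. If $K\Theta=1$, then $P\Theta\le1$. Either
$\Theta$ is a smooth rational $(-3)$-curve, and the right-hand side is at
most $5+0$, or $\Theta^2=-1$ and $p_a(\Theta)=1$. In the latter case it
is at most $2+3$, since $\Omega^1_\Theta\to\omega_\Theta$ has a kernel of
length at most $2$. Hence $h^0(\Omega^1_S(K))\le10$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gor}]
We argue according to the Kodaira dimension of $Y$.

\smallskip\noindent
\textbf{The case $\kappa(Y)=-\infty$.}
Suppose that $K+L$ is not nef. Since $LE\ge1$ for all $(-1)$-curves $E$,
the Cone Theorem leaves two possibilities. If $Y=\pp^2$ and $D$ is a
quartic or a quintic, then $\lambda=0$ and $M\le6v$. Otherwise $Y$ is a
$\pp^1$-bundle with $DF=3$. In the notation of \eqref{eq:tri} we then
have $v=3a+2\chi+2s$ and $L\Delta=2v+2\chi$. Hence
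$M+\lambda\le3v+6\chi<10v$.

Now let $K+L$ be nef. If $D_i$ is exceptional, then $h^0(N_i)=0$. For
$D_i\subset\Delta$ we have $\deg N_i\le2g_i-2+LD_i$, so
$h^0(N_i)\le g_i-1+LD_i$. Using $h^2(T_Y)=0$ and $(K+L)^2\ge0$, we obtain
\[
M\le10\chi(Y)-2K^2+\sum h^0(N_i)
\le10+6v-3L\Delta+\sum_{D_i\subset\Delta}(g_i-1).
\]
Thus $M+\lambda\le10+6v-2L\Delta$, which suffices unless $v=1$ and
$L\Delta=2$. In that case $KL=-1$ and $K^2\ge1$, so $L\equiv-K$ and $X$
is a del Pezzo surface of degree $1$. Also $M\le10+\sum_{D_i\subset\Delta}
(g_i-1)$. If $\Delta$ is irreducible, then (b) holds. Otherwise (a)
holds, unless $\Delta$ consists of two elliptic curves. These lie in
$|-K_X|$, and we have type $(F_1)$.

\smallskip\noindent
\textbf{The case $\kappa(Y)=0$.}
Here $M\le M(S)+\sum g_i$ and $M(S)\le19$. Each blow-up in $\sigma$
contributes at least $1$ to $KL$, so $-K^2\le KL$. Every component
satisfies $g_i\le(K+L)D_i$. Indeed, $g_i\le KD_i$ if $D_i$ is
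exceptional, $g_i\le LD_i$ otherwise, and $K$ is negative only on
$(-1)$-curves. Therefore
\[
\sum g_i\le(K+L)(L-K)\le v+KL=2v-L\Delta .
\]
So $M+\lambda\le19+2v$, which suffices unless $\Delta\ne0$ and $v\le2$.
Then $v=L\Delta=2$, $Y=S$, and the exceptional curves are rational. If
$\Delta$ is irreducible, then (b) holds.

Otherwise $\Delta=D_1+D_2$ with $LD_i=1$ and $g_i\le1$. If one of the
$D_i$ is elliptic, then $M(S)\le18$. So (a) holds unless both are
elliptic and $S$ is a K3 surface. Two elliptic curves on a K3 surface
cannot have intersection number $1$. Since $(D-D_1)D_1=1$, the curves
$D_1,D_2$ are fibres of one fibration and $D$ contains an exceptional
section. This is type $(F_2)$.

\smallskip\noindent
\textbf{The case $\kappa(Y)=1$.}
By Lemma~\ref{lem:k1}(iii) we may assume $g=0$. Suppose that $LF\ge2$ and
put $u=\delta LF$. Then $1\le u\le v-L\Delta$ by \eqref{eq:min}, and
Lemma~\ref{lem:k1} gives
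\[
M+\lambda\le5u+18+s+2\gamma\le4u+v+18\le5v+18-4L\Delta .
\]
For $\Delta=0$ this is less than $\mu(v)$. For $\Delta\ne0$ we have
$v\ge3$, and (a) holds.

If $LF=1$, then $D=\Sigma+V$ with $\Sigma$ a section and $V$ vertical. So
$k=\gamma=\lambda=q(Y)=0$. Each connected component $V'$ of $V$ has
$p_a(V')\ge1$, because $0\le LV'\le2p_a(V')-1$. Since $L\Sigma\ge0$, at
least two of these components meet $\Sigma$. Hence
$s':=h^0(\omega_V)\ge\max(2,s)$. Now $h^0(K+V)=n-1+s'$ and $(K+V)F=0$, so
$K+V-(n-2+s')F$ is effective. It follows that $v\ge n-2+s'$, and
\[
M\le10n-2+s\le10v+18-9s'\le10v .
\]
If $M=10v$, then $s=s'=2$. So $V$ has two connected components, each
meeting $\Sigma$ and containing the strict transform $\tilde F_j$ of a
smooth fibre. As $L\tilde F_j\ge1=LF$, these two fibres of $Y$ contain no
$(-1)$-curve. Thus $Y=S$ by Lemma~\ref{lem:blow}, and the type is
$(F_v)$.

\smallskip\noindent
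\textbf{The case $\kappa(Y)=2$.}
If $D=0$, apply Lemma~\ref{lem:smooth}. Otherwise the Index Theorem and
\eqref{eq:min} give $K_S^2<L\,\sigma^*K_S\le v-L\Delta$. If $\Delta\ne0$,
Lemmas~\ref{lem:k2} and~\ref{lem:smooth} yield
\[
M+\lambda\le10K_S^2+18+L\Delta\le10v+8-9L\Delta<10v .
\]
If $\Delta=0$, then $M\le M(S)\le\mu(K_S^2)$. This is less than $\mu(v)$
unless $K_S^2=2$ and $v=3$. In that case $Y=S$, and $D$ is an elliptic
curve or a cycle of rational curves with $KD=1$. So $|K|$ has a base
point on $D$, and $M\le32$ by Lemma~\ref{lem:smooth}.
\end{proof}

\section{Applications to stable surfaces}\label{sec:stable}

We now pass from pairs to possibly non-normal surfaces.

\subsection{Koll\'ar's gluing construction}\label{ssec:glue}
Let $X$ be a stable surface with normalisation
$\coprod(X_\alpha,\Delta_\alpha)$, where $\Delta_\alpha$ is the
conductor. By \cite[Thm.~5.13]{Kol13}, giving $X$ is equivalent to giving
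these stable lc pairs and an involution $\tau$ of the normalised
conductor that preserves the different. For given pairs there are
finitely many such involutions. Hence
\begin{equation}\label{eq:glue}
K_X^2=\sum v_\alpha,\qquad M(X)\le\sum M(X_\alpha,\Delta_\alpha).
\end{equation}
If $X$ is Gorenstein, then each $K_{X_\alpha}+\Delta_\alpha$ is Cartier,
the different is the sum of the preimages of the nodes of the conductor,
and $\tau$ fixes none of these points \cite[\S3.1.2]{FPR}.

\subsection{Numerology}

\begin{cor}\label{cor:all}
A family of stable surfaces with $K^2=v$ and $r$ irreducible components
has fewer than $10v+38r$ moduli. The moduli space of all stable surfaces
with $K^2=v$ has dimension less than $\max\{10v+38,\ 17566\,v\}$.
\end{cor}
\begin{proof}
The first claim follows from Theorem~\ref{thm:pairs} and \eqref{eq:glue}.
A stable lc surface pair with non-zero reduced boundary has volume at
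least $1/462$ \cite[Thm.~1.4]{LS}. So either $r=1$ or $r\le462v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gor}]
The value $\mu(v)$ is attained by Horikawa's surfaces for $v\le4$ and by
$(E_v)$ for $v\ge5$. Normal surfaces are covered by
Proposition~\ref{prop:gor}. So let $X$ be non-normal. Then every
$\Delta_\alpha$ is non-zero, and we assign to each pair one of the cases
(a), (b), (c) of that proposition.

Suppose that $\tau$ maps the boundary of a pair in case (b) to the
boundary of a pair in case (b), possibly the same one. By connectedness
there are no further pairs. So $v\le4$ and $M(X)\le10v+2\le\mu(v)$.

We show that otherwise $M(X)<10v$. The involution preserves the
$L$-degree of boundary components, which is $2$ in case (b) and $1$ in
case (c). Thus each pair in case (b) is glued to a pair in case (a).
Moreover $\tau$ permutes the components of genus $2$ with zero different,
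so $\sum_{\rm(b)}\lambda_\alpha\le\sum_{\rm(a)}\lambda_\alpha$. If case
(a) occurs, then \eqref{eq:glue} gives $M(X)<10v$.

If it does not occur, all the pairs are of type $(F_{v_\alpha})$. Each
boundary curve is then elliptic and carries exactly one point of the
different, so $\tau$ cannot map it to itself. Hence two distinct boundary
curves have the same $j$-invariant. This is a non-trivial condition on
the irreducible $10v$-dimensional family of collections of pairs, and
again $M(X)<10v$.

For $v\ge5$ the only component of dimension $10v$ is therefore the
closure of $(E_v)$. Its general member is not smoothable, by
Lemma~\ref{lem:smooth}.
\end{proof}

\subsection{An example}
The slope $10$ fails for surfaces that are neither irreducible nor
Gorenstein. We use the K3 surfaces that also underlie Liu's examples of
small volume \cite{Liu}.

Let $S$ be a general elliptic K3 surface with a section $\Sigma$ and a
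fibre of type $II^*$. It has $10$ moduli. Let $F$ be a nodal fibre, and
let $\Sigma,C_1,\dots,C_5$ be the chain joining $F$ to the trivalent
component $C_6$ of the $II^*$ fibre. Blow up $C_2\cap C_3$, with
exceptional curve $E$. Then blow up the node of $F$, a point of
$E_1\cap F$ and the point $E_1\cap E_2$, where $E_1,E_2,E_3$ are the
successive exceptional curves.

Contract $E_1$, $E_2$, the two short arms at $C_6$, and the chains
$\Sigma+C_1+C_2$ and $C_5+C_4+C_3$. Take $\Delta=F+C_6$. Both components
are rational, and their differents have coefficients
$\frac12,\frac23,\frac67$. One finds
\[
K_Y=E+E_1+2E_2+4E_3,\qquad
LF=LC_6=\tfrac1{42},\quad LE=\tfrac17,\quad LE_3=\tfrac16 .
\]
Thus $L$ is effective and non-negative on its components, hence nef, and
$L^2=\frac2{42}+\frac17+\frac46=\frac67$. Take the lc models of $r\ge2$
independent such pairs and glue them in a cycle, identifying $F$ on each
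with $C_6$ on the next. The resulting stable surfaces have $K^2=6r/7$ and
$10r=\frac{35}{3}K^2$ moduli.

\section{Stable pairs of arbitrary dimension}\label{sec:higher}

In this section we prove Theorem~\ref{thm:linear}. The role of
Lemma~\ref{lem:blow} is taken by the following statement. Its proof uses
a reduction to toroidal valuations, as in the boundedness theorems
\cite{Ale,HMX13}.

\begin{lem}\label{lem:count}
Let $U$ be a smooth quasi-projective variety. Up to isomorphism, only
countably many stable lc pairs $(X,\Delta)$ with rational coefficients
admit a birational map $U\dashrightarrow X$ that takes every prime
divisor of $U$ to a prime divisor of $X$ not contained in $\Supp\Delta$.
\end{lem}
\begin{proof}
Fix a smooth projective compactification $\bar U$ with simple normal
crossing boundary $\Gamma$. Take a common resolution $p\colon W\to X$,
$q\colon W\to\bar U$, and set
$E=q^*(K_{\bar U}+\Gamma)-p^*(K_X+\Delta)$. The coefficient of a prime
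divisor $P$ in $E$ is the difference of log discrepancies
$a(P;X,\Delta)-a(P;\bar U,\Gamma)$. The hypotheses give $q_*E\ge0$, and
$-E$ is $q$-nef. So $E\ge0$ by the negativity lemma.

Let $P$ be a prime divisor of $X$ that is exceptional over $\bar U$. On
$W$ it is covered by $q$-contracted curves. The general one has negative
intersection with $E$, because $K_X+\Delta$ is ample. Thus
$P\subset\Supp E$ and $a(P;\bar U,\Gamma)<a(P;X,\Delta)\le1$. Being an
integer, $a(P;\bar U,\Gamma)$ is zero.

The divisors of log discrepancy zero are obtained by repeatedly blowing
up strata of $\Gamma$, so they form a countable set. The prime divisors
of $X$ are those of $U$ together with finitely many from this set. This
finite subset and its coefficients in $\Delta$ determine the
log-canonical ring, as a ring of rational pluricanonical forms on $U$
with prescribed poles. Hence they determine $(X,\Delta)$.
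\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
We may assume $1\in I$. Formula \eqref{eq:glue} holds for stable pairs of
any dimension, since the normalised conductor with its different is a
union of stable pairs and so has finitely many automorphisms. Thus we may
assume that $X$ is normal.

By \cite[Thm.~1.3]{HMX14} there is an integer $m=m(n,I)$ such that
$|\lfloor m(K_X+\Delta)\rfloor|$ defines a birational map. Let $Y\to X$
be a log resolution on which the moving part $|H|$ is free. Let $B$ be
the strict transform of $\Delta$ plus the reduced exceptional divisor,
and let $D=\sum D_i$ be its support. Then $\vol(K_Y+B)=v$, and
$m(K_Y+B)-H$ is $\QQ$-effective. Put $A=K_Y+D+(n+2)H$.

\smallskip\noindent
\textbf{Step 1:} \emph{$M(X,\Delta)\le h^0(A)$.}

Choose $n+2$ general sections of $H$. They define a birational morphism
$f$ from $Y$ onto a hypersurface $Z\subset\pp^{n+1}$.
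Lemma~\ref{lem:count} applies to $U=Z_{\rm reg}\setminus\Supp f_*D$, so
it suffices to count the parameters of $(Z,f_*D)$.

By Lemma~\ref{lem:char}, $Z$ depends on at most $h^0(K_Y+(n+2)H)$
parameters. Now fix $Z$ and a finite linear projection $Z\to\pp^n$. A
divisor $f(D_i)$ is determined by its image in $\pp^n$ up to finitely
many choices. So it depends on at most $h^0(K_{D_i}+(n+1)H|_{D_i})$
parameters, again by Lemma~\ref{lem:char}. Since
$\bigoplus\omega_{D_i}\subset\omega_D$, we obtain
\[
M(X,\Delta)\le h^0(K_Y+(n+2)H)+h^0\bigl(\omega_D((n+2)H)\bigr)=h^0(A),
\]
the equality being Kawamata--Viehweg vanishing.

\smallskip\noindent
\textbf{Step 2:} \emph{conclusion of the proof.}

We compare volumes in the manner of \cite[\S3]{HMX13}. For $j\ge1$, the
function $h^0(K_Y+jH)$ is a polynomial of degree $n$. It cannot vanish at
all of $1,\dots,n+1$, so $K_Y+(n+1)H$ is effective. Hence $A-H$ is
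effective and $|A|$ is birational. The degree bound for non-degenerate
projective varieties gives
\[
h^0(A)\le\vol(A)+n\le(n+1)\vol(A).
\]
Let $\delta=\min I$. Then
\[
K_Y+B+(n+2)H-\delta A=(B-\delta D)+(1-\delta)\bigl(K_Y+(n+2)H\bigr)
\]
is $\QQ$-effective. Therefore $\delta^n\vol(A)\le(1+m(n+2))^nv$, and we
may take
\[
c(n,I)=(n+1)\Bigl(\frac{1+m(n+2)}{\delta}\Bigr)^n. \qedhere
\]
\end{proof}

\end{document}
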